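# The algebra of valuations on a Riemannian manifold and the integral geometry of isotropic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebra of smooth valuations on any Riemannian manifold is canonically isomorphic to the algebra of sections of the bundle of translation-invariant valuations on its tangent spaces. It follows that every isotropic space has the same algebra of invariant valuations as its flat model, which answers a question of Solanes and Wannerer. A single isomorphism identifies the local, semi-local and global kinematic formulas of the two spaces. We also determine all angular valuations on a Riemannian manifold, which settles the remaining half of a conjecture of Bernig, Fu and Solanes.

## 1. Introduction

Let $\mathcal V(M)$ be Alesker's algebra of smooth valuations on an $n$-manifold $M$. Let $\mathcal C(M)$ be the $\mathcal V(M)$-module of smooth curvature measures, and $\operatorname{glob}\colon\mathcal C(M)\to\mathcal V(M)$ the globalization map. For a vector space $E$, the translation-invariant elements form graded spaces $\operatorname{Val}(E)$ and $\operatorname{Curv}(E)$. If $M$ is Riemannian, its intrinsic volumes $V_k^M$ span the Lipschitz–Killing algebra $\mathcal{LK}(M)$.

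An *isotropic space* is a connected Riemannian manifold $M$, $n\ge2$, with a closed group $G$ of isometries acting transitively on the unit tangent bundle. Fix $o\in M$ with stabilizer $H$, and put $E=T_oM$. The *flat model* of $(M,G)$ is $(E,H\ltimes E)$. The local and global kinematic formulas are the coproducts on $\mathcal C(M)^G$ and $\mathcal V(M)^G$ given by
$$K(\Phi)(A,U;B,U')=\int_G\Phi(A\cap gB,U\cap gU')\,dg,\qquad k(\mu)(A,B)=\int_G\mu(A\cap gB)\,dg .$$
The semi-local formula is $\bar k=(\mathrm{id}\otimes\operatorname{glob})K$.

### Previous results

Determining the algebra $\mathcal V(M)^G$ for the compact rank one symmetric spaces is one of the three main problems listed in Bernig's survey [B, §7]. Solanes and Wannerer [SW] asked:

> *Given two isotropic spaces with isomorphic isotropy groups, are their algebras of invariant valuations isomorphic?*

The answer is classically yes for real space forms. It was proved for complex space forms by Bernig, Fu and Solanes [BFS1], and for $(S^6,\mathrm G_2)$ and $(S^7,\mathrm{Spin}(7))$ in [SW], by explicit computation in each case. Bernig, Fu, Solanes and Wannerer [BFSW] explained the complex case by constructing a copy of $\operatorname{Val}^{\mathrm U(m)}$ on every Kähler manifold. To my knowledge, the quaternionic and octonionic cases have remained open.

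Two general results were known. Howard's transfer principle [H, BFS1] identifies the local operators $K$ of an isotropic space and its flat model, but it respects neither globalization nor products. Alesker [A1] identified the *associated graded* algebra of $\mathcal V(M)$ with the algebra $\Gamma(\operatorname{Val}(TM))$ of smooth sections.

The same program led to the study of angular curvature measures (see §6). A valuation is *angular* if multiplication by it preserves them. Bernig, Fu and Solanes [BFS1] conjectured that the algebra $\mathfrak a(M)$ of angular valuations equals $\mathcal{LK}(M)$. Wannerer [W] proved $\mathcal{LK}(M)\subset\mathfrak a(M)$ and left the converse open. A variant for invariant curvature measures on complex space forms was solved in [BFS2], where additional solutions appear.

### New results

**Theorem A.** *For every Riemannian manifold $M$ there are linear isomorphisms*
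$$\rho\colon\mathcal V(M)\to\Gamma(\operatorname{Val}(TM)),\qquad \rho\colon\mathcal C(M)\to\Gamma(\operatorname{Curv}(TM))$$
*with the following properties.*

1. *$\rho(\mu\cdot\nu)=\rho(\mu)\cdot\rho(\nu)$, $\ \rho(\mu\cdot\Phi)=\rho(\mu)\cdot\rho(\Phi)$, and $\rho\circ\operatorname{glob}=\operatorname{glob}\circ\rho$.*
2. *$\rho$ preserves the filtrations and induces the canonical isomorphisms of the associated graded spaces.*
3. *$\rho$ commutes with pull-back by totally geodesic isometric immersions, in particular by isometries.*

*There is a second family $\tilde\rho$ that has the same properties and also satisfies $\tilde\rho(V_k^M)=V_k$ for all $k$.*

The map $\rho$ is given by the finite formula (3) below. One expands a valuation in normal coordinates and then "translates the Steiner point to the origin", reading powers of the Steiner point as Alesker products.

**Theorem B.** *Let $(M,G)$ be an isotropic space, and let the index $0$ refer to its flat model.*

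1. *There are canonical filtered isomorphisms $\Theta\colon\operatorname{Val}(E)^H\to\mathcal V(M)^G$ of algebras and $\Theta\colon\operatorname{Curv}(E)^H\to\mathcal C(M)^G$ of modules. They commute with globalization.*
2. *There is $u\in\operatorname{Val}(E)^H$, with degree zero part $\chi$, such that $J=\Theta(u^{-1}\,\cdot\,)$ satisfies*
$$K_MJ=(J\otimes J)K_0,\qquad \bar k_MJ=(J\otimes J)\bar k_0,\qquad k_MJ=(J\otimes J)k_0 .$$
3. *With $I=\Theta(u^{-1/2}\,\cdot\,)$, the principal kinematic formula is $k_M(\chi)=(I\otimes I)k_0(\chi)$.*

For example, the invariant valuations on the octonionic projective and hyperbolic planes form the 143-dimensional algebra that Kotrbatý and Wannerer [KW] presented by generators and relations. (They use convolution, which Alesker's Fourier transform [A3] turns into the product.) The kinematic formulas of [KW] hold on these planes with unchanged constants in the transported basis. Likewise, those of Bernig and Solanes [BS] hold on the quaternionic projective and hyperbolic planes.

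We do not expand the transported bases in invariant differential forms. For $\mathrm{Sp}(m)\mathrm{Sp}(1)$ with $m\ge3$, Theorem B reduces the curved problem to the flat one, which we do not solve.

**Corollary.** *Let $H\subset\mathrm O(n)$ be closed. On every manifold with an $H$-structure, $\tilde\rho^{-1}$ gives a canonical subalgebra of $\mathcal V(M)$ that contains $\mathcal{LK}(M)$ and is isomorphic to $\operatorname{Val}(\mathbb R^n)^H$. It also gives a module of curvature measures over this subalgebra, isomorphic to $\operatorname{Curv}(\mathbb R^n)^H$.*

Indeed, $H$-invariant elements define sections. Quaternionic submanifolds of quaternion-Kähler manifolds are totally geodesic [G], so these algebras are compatible with restriction to them. This is a quaternionic counterpart of [BFSW].

For the last theorem, define $Q=\bigoplus_{k\ge n/2}Q_k\subset\operatorname{Val}(\mathbb R^n)$ as follows.

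- For $n/2\le k\le n-2$, take the even valuations of degree $k$ whose Klain function is a quadratic form in the Plücker coordinates. Let $Q_k$ be the irreducible $\mathrm O(n)$-summand with Young diagram $(2^{n-k})$. For instance, $Q_{n-2}$ is the module of Weyl tensors.
- $Q_{n-1}$ consists of the even elements of $\operatorname{Val}_{n-1}$, and $Q_n=\operatorname{Val}_n$.

**Theorem C.** *For every connected Riemannian manifold of dimension $n\ge2$,*
$$\mathfrak a(M)=\mathcal{LK}(M)+\rho^{-1}\,\Gamma(Q(TM)).$$

So the conjecture $\mathfrak a(M)=\mathcal{LK}(M)$ is false as stated. It is true modulo valuations of filtration degree at least $\lceil n/2\rceil$, and this bound is sharp.

## 2. Known facts

Everything is real-valued, and forms are twisted by the orientation bundle of $M$. A smooth curvature measure is a functional
$$\Phi(A,U)=\int_{N(A)|_U}\omega+\int_{A\cap U}\eta .$$
Here $A$ is a compact submanifold with corners, $N(A)$ is its conormal cycle, $U$ is a Borel set, $\omega$ is an $(n-1)$-form on the cosphere bundle, and $\eta$ is an $n$-form on $M$. Smooth valuations are the functionals $\operatorname{glob}\Phi=\Phi(\cdot,M)$. Both spaces carry the quotient Fréchet topology from forms. Curvature measures can be multiplied by smooth functions, and we write $\Phi_f=\operatorname{glob}(f\Phi)$.

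**(F1)** [A1, A2, AB; BFS1, §2.2] $\mathcal V(M)$ is a commutative algebra with unit $\chi$, and $\mathcal C(M)$ is a module over it. Both products are continuous. Globalization and multiplication by functions are $\mathcal V(M)$-linear. Pull-back by immersions is continuous and respects these structures.

**(F2)** [A1; SW, §3] Let $h_t(y)=ty$ on $T_xM$. Let $\mathcal V_k(M)$ consist of the $\mu$ with $h_t^*\exp_x^*\mu=o(t^{k-1})$ as $t\downarrow0$, for every $x$. Then $\mathcal V_0=\mathcal V(M)$ and $\mathcal V_{n+1}=0$. The *symbol*
$$\Lambda_k\mu(x)=\lim_{t\downarrow0}t^{-k}h_t^*\exp_x^*\mu$$
defines a surjection $\mathcal V_k\to\Gamma(\operatorname{Val}_k(TM))$ with kernel $\mathcal V_{k+1}$. The same holds for curvature measures, with filtration $\mathcal C_k$. Symbols are multiplicative.

**(F3)** [BFS1, §2.2; SW, §3] Splitting the tangent spaces of the sphere bundle by the Levi-Civita connection turns forms on $SM$ into translation-invariant forms on the $S(T_xM)$. This induces a linear isomorphism $\tau\colon\mathcal C(M)\to\Gamma(\operatorname{Curv}(TM))$. For $\Phi\in\mathcal C_k$, the section $\tau\Phi$ equals $\Lambda_k\Phi$ plus terms of higher degree.

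**(F4)** [A4, FW] The valuation $V_k^M$ lies in $\mathcal V_k$ and has symbol $V_k$. It equals $c_k(V_1^M)^k$ with a universal constant $c_k>0$. It is represented by universal polynomials in the solder, connection and curvature forms.

In an isotropic space $G$ is unimodular. Indeed, the modular function descends to $M$, and its logarithmic differential is an invariant 1-form, hence zero. We normalize Haar measure so that $\{g:gy\in U\}$ has measure $\operatorname{vol}(U)$.

**(F5)** [Fu1; BFS1, §2.3] In an isotropic space $\mathcal C(M)^G$ is finite-dimensional, and the coproduct $K$ exists and is cocommutative. For compact submanifolds with corners $A,X$ and any $\Phi\in\mathcal C(M)$, the total variation of $\Phi(A\cap gX,\cdot)$ is integrable in $g$.

**(F6)** [BFS1, Theorem A.1; Fu2] For $r\in C^\infty(G)$, the functional $\mu_{X,r}=\int_Gr(g)\chi(\,\cdot\cap gX)\,dg$ is a smooth valuation, and
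$$(\mu_{X,r}\cdot\Phi)(A,U)=\int_Gr(g)\,\Phi(A\cap gX,U)\,dg .$$

The map $r\mapsto\mu_{X,r}$ is continuous by the closed graph theorem. In $\mathbb R^n$ the same product formula holds for smooth measures on affine planes, and for compactly supported smooth measures on half-spaces. To see this, work on a fixed ball and replace planes and half-spaces by large discs and cubes.

## 3. Construction of $\rho$

Let $E$ be a Euclidean space of dimension $n$, with orthonormal coordinates $y_1,\dots,y_n$. Let $P_j\subset\mathcal V(E)$ and $P_j'\subset\mathcal C(E)$ be the subspaces on which $h_t^*=t^j$ for all $t>0$. Their elements need not be translation-invariant. Then $P=\bigoplus P_j$ is a graded algebra and $P'=\bigoplus P'_j$ is a graded $P$-module.

**Lemma 3.1.** *Let $B\subset E$ be an open ball about $0$. There are continuous linear maps $\mathcal V(B)\to P_j$, $\mu\mapsto\mu^{(j)}$, for $j\geq0$, such that for every $m$*
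$$h_t^*\mu=\sum_{j=0}^mt^j\mu^{(j)}+o(t^m)\quad\text{in }\mathcal V(B)\text{ as }t\downarrow0 .$$
*The same holds for curvature measures and functions. The coefficients depend only on the germ at $0$. They commute with globalization and with pull-back by linear injections. For each product in (F1), $(ab)^{(j)}=\sum_{i}a^{(i)}b^{(j-i)}$. Finally, $P_j=P'_j=0$ for $j<0$.*

*Proof.* On the cosphere bundle $B\times S^{n-1}$, the map $h_t$ acts by $(y,v)\mapsto(ty,v)$, which is smooth in $t\in[0,1]$. Apply Taylor's theorem at $t=0$ to the pulled-back forms $h_t^*\omega$ and $h_t^*\eta$. The coefficients of $t^j$ are polynomial in $y$, of weight $j$ when $y_i$ and $dy_i$ have weight one. They therefore define an element of $P_j$ that depends continuously on $(\omega,\eta)$.

Asymptotic expansions are unique, and an element of $P_j$ is determined by its germ at $0$. So $\mu^{(j)}$ depends only on the germ of $\mu$. The compatibilities follow from uniqueness and (F1). The last assertion holds because $h_t^*\mu$ converges as $t\downarrow0$. The proof for curvature measures is identical. ∎

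Let $\Delta\in\operatorname{Curv}_0(E)$ be Federer's curvature measure of degree zero, so that $\operatorname{glob}\Delta=\chi$. The coordinates of the Steiner point are the valuations
$$s_i=\Delta_{y_i}\in P_1 .$$

Let $\partial_i$ be the derivative of pull-back by translation in the $i$th direction, so $\partial_i\mu(A)=\frac d{da}\big|_0\mu(A+ae_i)$. On forms this is a Lie derivative. By (F1), the $\partial_i$ are commuting continuous operators that satisfy the Leibniz rule for all our products. Since $h_t^*\partial_i=t^{-1}\partial_ih_t^*$, they lower the degree in $P$ and $P'$ by one. Translation invariance of $\Delta$ gives
$$\partial_is_j=\delta_{ij}\chi. \tag{1}$$

For $a$ in $P$ or $P'$ define
$$\Pi(a)=\sum_{\alpha\in\mathbb N_0^n}\frac{(-s)^\alpha}{\alpha!}\cdot\partial^\alpha a, \tag{2}$$
where all products are Alesker products. If $a$ has degree $j$, only terms with $|\alpha|\le j$ occur. In algebra, (2) is known as the Dixmier map of commuting locally nilpotent derivations with slices $s_i$; see [Fr].

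Let $Y_i$ be the operator $\Phi\mapsto y_i\Phi-s_i\cdot\Phi$ on $\mathcal C(E)$. The $Y_i$ commute with each other and with multiplication by functions and by valuations.

**Lemma 3.2.**

1. *$\Pi$ projects $P_j$ onto $\operatorname{Val}_j(E)$ and $P'_j$ onto $\operatorname{Curv}_j(E)$. In particular, it vanishes in degrees $j>n$.*
2. *$\Pi(\mu\cdot a)=\Pi(\mu)\cdot\Pi(a)$ for $\mu\in P$ and $a\in P$ or $P'$. Also $\Pi$ commutes with $\operatorname{glob}$.*
3. *$\Pi(p\Phi)=p(Y)\Pi(\Phi)$ for every polynomial $p$. In particular, $Y_i\operatorname{Curv}_j\subset\operatorname{Curv}_{j+1}$.*
4. *$\Pi$ commutes with pull-back by linear isometric embeddings.*

*Proof.* 1. The map $\Pi$ preserves degrees and fixes translation-invariant elements. By (1),
$$\partial_i\Pi(a)=-\sum_{\alpha_i\ge1}\frac{(-s)^{\alpha-e_i}}{(\alpha-e_i)!}\,\partial^\alpha a+\sum_\alpha\frac{(-s)^\alpha}{\alpha!}\,\partial^{\alpha+e_i}a=0 .$$
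So $\Pi(a)$ is translation-invariant.

2. Insert the Leibniz formula
$$\frac{\partial^\gamma(\mu\cdot a)}{\gamma!}=\sum_{\alpha+\beta=\gamma}\frac{\partial^\alpha\mu}{\alpha!}\cdot\frac{\partial^\beta a}{\beta!}$$
into (2). Globalization commutes with $\partial_i$ and with multiplication by $s_i$.

3. Use the same computation together with Taylor's formula $\sum_\alpha(-s)^\alpha\partial^\alpha p(y)/\alpha!=p(y-s)$.

4. The terms of (2) with $|\alpha|=m$ are, up to a constant, the full contraction of $s^{\otimes m}$ with the $m$th derivative of $a$. Hence $\Pi$ does not depend on the orthonormal basis. Given a subspace $F$, choose a basis adapted to it. The measure $\Delta$ restricts to the corresponding measure of $F$. So $s_i|_F$ vanishes for normal indices $i$, and is a Steiner coordinate of $F$ for tangential ones. Tangential derivatives commute with restriction, and the claim follows. ∎

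**Proof of Theorem A for $\rho$.** For a valuation or curvature measure $a$ on $M$, put
$$\boxed{\ \rho(a)_x=\sum_{j=0}^n\Pi\big((\exp_x^*a)^{(j)}\big).\ } \tag{3}$$

This is a smooth section. Indeed, a local orthonormal frame turns the maps $\exp_x$ into a smooth family of open embeddings $B\to M$ of one small ball. Pulling back representing forms shows that $x\mapsto\exp_x^*a$ is smooth with values in $\mathcal V(B)$ or $\mathcal C(B)$. The remaining operations in (3) are continuous, linear and independent of $x$.

Property 1 follows from Lemma 3.1 and Lemma 3.2(2). Truncating at $j=n$ loses nothing, by Lemma 3.2(1).

Suppose $a$ has filtration degree at least $k$. Then $(\exp_x^*a)^{(j)}=0$ for $j<k$, while $(\exp_x^*a)^{(k)}=\Lambda_ka(x)$ is translation-invariant and so is fixed by $\Pi$. Thus
$$\rho(a)=\Lambda_ka+\text{terms of degree}>k .$$
This is property 2. By (F2), $\rho$ is bijective on the associated graded spaces. The filtrations are finite, so $\rho$ is bijective.

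A totally geodesic isometric immersion $\iota$ satisfies $\iota\circ\exp_x=\exp_{\iota(x)}\circ\, d\iota_x$ near $0$. Property 3 therefore follows from Lemma 3.1 and Lemma 3.2(4). ∎

The family $\tilde\rho$ is constructed in §5. We record one consequence of Lemma 3.2(3). If $f\in C^\infty(M)$ and $p$ is the Taylor polynomial of order $n$ of $f\circ\exp_x$ at $0$, then
$$\rho(f\Phi)_x=p(Y)\,\rho(\Phi)_x. \tag{4}$$

## 4. Proof of Theorem B

The map $\rho$ is $G$-equivariant. Evaluation at $o$ identifies $G$-invariant sections with $H$-invariant elements of the fibre. Hence $\rho_o=\rho(\cdot)_o$ maps $\mathcal V(M)^G$ and $\mathcal C(M)^G$ bijectively onto $\operatorname{Val}(E)^H$ and $\operatorname{Curv}(E)^H$. Its inverse $\Theta$ proves part 1.

The next two lemmas apply to every isotropic space, including the flat model. For $\ell\in(\mathcal C(M)^G)^*$ put
$$T_\ell=(\mathrm{id}\otimes\ell)K\in\operatorname{End}(\mathcal C(M)^G).$$
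Define $\varepsilon\in(\mathcal C(M)^G)^*$ by $\Phi(A,U)=\varepsilon(\Phi)\operatorname{vol}(U)$ for $U\subset\operatorname{int}A$. For such $A$ and $U$,
$$K(\Phi)(A,U;B,U')=\int_G\Phi(B,g^{-1}U\cap U')\,dg=\operatorname{vol}(U)\,\Phi(B,U').$$
Thus $(\varepsilon\otimes\mathrm{id})K=\mathrm{id}$, that is,
$$\varepsilon\circ T_\ell=\ell. \tag{5}$$

The first lemma is a form of the fundamental theorem of algebraic integral geometry [BFS1]. We include the short proof.

**Lemma 4.1.** *There is $\bar\varepsilon\in(\mathcal V(M)^G)^*$ with $\varepsilon=\bar\varepsilon\circ\operatorname{glob}$. The pairing $\bar\varepsilon(\mu\cdot\nu)$ is nondegenerate, and $k(\mu\cdot\nu)=(\mu\otimes\chi)k(\nu)=(\chi\otimes\mu)k(\nu)$.*

*Proof.* We have $\operatorname{glob}(\mu\cdot\Theta\Delta)=\mu$. So $\operatorname{glob}\colon\mathcal C(M)^G\to\mathcal V(M)^G$ is onto, and an invariant valuation is determined by its action on $\mathcal C(M)^G$.

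If $\ell\in(\mathcal V(M)^G)^*$ is evaluation at $X$, then (F6) shows that $T_{\ell\circ\operatorname{glob}}$ is multiplication by $\mu_{X,1}$. Evaluations span the dual space. We therefore obtain a linear map $\ell\mapsto\mu_\ell\in\mathcal V(M)^G$ with $T_{\ell\circ\operatorname{glob}}\Phi=\mu_\ell\cdot\Phi$. It is injective by (5), hence bijective.

Choose $\bar\varepsilon$ with $\mu_{\bar\varepsilon}=\chi$. Then (5) gives $\varepsilon=\bar\varepsilon\circ\operatorname{glob}$, and then $\bar\varepsilon(\mu_\ell\cdot\nu)=\ell(\nu)$. This proves nondegeneracy. The last assertion follows from $(\mathrm{id}\otimes\ell)k(\nu)=\mu_\ell\cdot\nu$ and cocommutativity. ∎

Let $\mathcal Z$ be the algebra of operators on $\operatorname{Curv}(E)$ generated by $Y_1,\dots,Y_n$ and by multiplication by elements of $\operatorname{Val}(E)$. It is commutative, and it depends only on the Euclidean space $E$.

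**Lemma 4.2.** *Each operator $\Theta^{-1}T_\ell\,\Theta$ is the restriction to $\operatorname{Curv}(E)^H$ of an element of $\mathcal Z$.*

*Proof.* The functionals $\ell(\Psi)=\Psi_f(X)$ span the dual of $\mathcal C(M)^G$, so it suffices to treat these. Fix $X$ and $\Phi$. For $b\in C^\infty(M\times G)$ put
$$S_b\Phi(A,U)=\int_G\int_Ub(y,g)\,\Phi(A\cap gX,dy)\,dg .$$
Only a compact set of $g$ contributes, so by (F5) this number depends continuously on $b$. For $b(y,g)=f(g^{-1}y)$ we have $S_b\Phi=T_\ell\Phi$.

If $b(y,g)=f_1(y)r(g)$, then $S_b\Phi=f_1(\mu_{X,r}\cdot\Phi)$ by (F6). This is a continuous bilinear function of $(f_1,r)$ with values in $\mathcal C(M)$. The space $C^\infty(M\times G)$ is the completed projective tensor product of $C^\infty(M)$ and $C^\infty(G)$; see [T]. Hence $b\mapsto S_b\Phi$ is a continuous linear map into $\mathcal C(M)$.

Put $b_\alpha(g)=\partial_y^\alpha b(\exp_oy,g)|_{y=0}$. Then
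$$\rho_o(S_b\Phi)=\sum_{|\alpha|\le n}\frac1{\alpha!}\,Y^\alpha\,\rho_o(\mu_{X,b_\alpha})\cdot\rho_o(\Phi).$$
For $b=f_1r$ this follows from (4) and Theorem A. For general $b$ it follows by linearity, density and continuity. The operator applied to $\rho_o(\Phi)$ on the right lies in $\mathcal Z$ and does not depend on $\Phi$. ∎

**Proof of parts 2 and 3.** By Lemma 4.1 for the flat model, there is $u\in\operatorname{Val}(E)^H$ with
$$\bar\varepsilon_M(\Theta\varphi)=\bar\varepsilon_0(u\cdot\varphi)\qquad\text{for all }\varphi\in\operatorname{Val}(E)^H .$$
Take $\varphi=\operatorname{vol}$. Since $\Theta(\operatorname{vol})=\operatorname{vol}_M$, the degree zero part of $u$ is $\chi$. So $u^{-1}$ and $u^{\pm1/2}$ are defined by finite binomial series, and $\varepsilon_M\circ J=\varepsilon_0$.

Consider the coproduct $K'=(J\otimes J)^{-1}K_MJ$ on $\operatorname{Curv}(E)^H$. Its operators are
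$$T'_\ell=(\mathrm{id}\otimes\ell)K'=J^{-1}\,T^M_{\ell\circ J^{-1}}\,J .$$
They satisfy $\varepsilon_0T'_\ell=\ell$ by (5), and they are restrictions of elements of $\mathcal Z$ by Lemma 4.2. The operators $T^0_\ell$ of the flat model have the same two properties, because $\Theta$ is the identity for that model. In particular, the two families commute.

The Eckmann–Hilton argument now gives, for all $\ell,\ell'$,
$$(\ell'\otimes\ell)K'=\ell'T'_\ell=\varepsilon_0T^0_{\ell'}T'_\ell=\varepsilon_0T'_\ell T^0_{\ell'}=\ell\, T^0_{\ell'}=(\ell\otimes\ell')K_0 .$$
Since $K_0$ is cocommutative, $K'=K_0$. Since $J$ commutes with globalization, globalizing one or both factors proves the rest of part 2.

Finally, $\chi=Ju$, and Lemma 4.1 gives
$$k_M(\chi)=(J\otimes J)k_0(u)=(J\otimes J)\big((u^{1/2}\otimes u^{1/2})k_0(\chi)\big)=(I\otimes I)k_0(\chi).\qquad∎$$

## 5. Taylor coefficients and the Lipschitz–Killing algebra

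The irreducible $\mathrm O(n)$-modules $[\lambda]$ are indexed by Young diagrams whose first two columns have total length at most $n$. Write $S^m=\operatorname{Sym}^m\mathbb R^n$. We use the following classical rules; see [GW, HTW].

- **(R1)** The constituents of $[\lambda]\otimes\mathbb R^n$ arise from $\lambda$ by adding or removing one box. The module $[\lambda]$ occurs in $(\mathbb R^n)^{\otimes|\lambda|}$.
- **(R2)** The constituents of a tensor product of $r$ symmetric powers have at most $r$ rows.
- **(R3)** The restriction of $[\lambda]$ to $\mathrm O(n-1)$ is multiplicity free. Its constituents have at most one row fewer than $\lambda$.
- **(R4)** For $2m\le n$, the $\mathrm{GL}(n)$-module with diagram $(2^m)$ restricts to $\bigoplus_{i=0}^m[2^i]$.

Fix $x\in M$ and an isometry $T_xM\cong\mathbb R^n$, and abbreviate $(\exp_x^*a)^{(j)}$ to $a^{(j)}$. In normal coordinates the metric is a matrix $g(y)$ with Taylor series $1+\sum_{m\ge2}g_m$, where $g_m\in S^m\otimes S^2$. We trivialize $TM$ by the orthonormal frame $g(y)^{-1/2}$.

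**Lemma 5.1.** *Let $W\subset\operatorname{Curv}_l(\mathbb R^n)$ be a finite-dimensional submodule, and suppose that $\tau\Phi$ is given by a $W$-valued function $w(y)$. Then $\Phi^{(l+d)}$ lies in a finite sum of equivariant images of the modules*
$$W\otimes S^{m_0}\otimes\bigotimes_{i=1}^r(S^{m_i}\otimes S^2),\qquad m_0\ge0,\quad m_1,\dots,m_r\ge2,\quad \sum_{i=0}^rm_i=d. \tag{6}$$
*Moreover, $\Phi^{(l)}=w(0)$ and $\Phi^{(l+1)}=\sum_iy_i\,\frac{\partial w}{\partial y_i}(0)$.*

*The valuation $(V_1^M)^{(1+d)}$ lies in such a sum with $W$ trivial and $m_0=0$.*

*Proof.* For any metric $g$ near $0$ and any $W$-valued function $w$, let $\Phi(g,w)$ be the curvature measure obtained from (F3). It is represented by forms whose coefficients at $(y,v)$ are universal smooth functions of $v$, $g(y)$, $\partial g(y)$ and $w(y)$, linear in $w(y)$. The construction is $\mathrm O(n)$-equivariant.

Multiplying a metric by $t^2$ leaves its connection unchanged and multiplies curvature measures of degree $l$ by $t^l$. Hence
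$$h_t^*\Phi(g,w)=t^l\,\Phi\big(g(t\,\cdot),w(t\,\cdot)\big).$$
Let $w_m\in S^m\otimes W$ be the Taylor terms of $w$. By the chain rule, the coefficient of $t^{l+d}$ is an equivariant polynomial in the $g_m$ and $w_m$. It is linear in the $w_m$ and has total weight $d$, where $g_m$ and $w_m$ have weight $m$. Its multihomogeneous parts factor through the modules (6).

For $d\le1$ no $g_m$ occurs. The coefficient is then the one for the flat metric, which gives the stated formulas.

For $V_1^M$ the argument is the same. By (F4), its representing forms are universal smooth functions of $v,g,\partial g,\partial^2g$, and $h_t^*V_1^g=tV_1^{g(t\,\cdot)}$. ∎

Since $\Pi$ is equivariant, the same module statements hold for $\rho(\Phi)_{l+d}(x)$ and $\rho(V_1^M)_{1+d}(x)$, where the subscript denotes the degree.

We need two theorems on $\operatorname{Val}(\mathbb R^n)$.

- **Hard Lefschetz** [A3]. For $d\le n/2$, multiplication by $V_1^{n-2d}$ is an isomorphism $\operatorname{Val}_d\to\operatorname{Val}_{n-d}$.
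- **Decomposition** [ABS]. The complexified $\mathrm{SO}(n)$-module $\operatorname{Val}_d$ is multiplicity free. Its highest weights are exactly those with $\lambda_j=0$ for $j>\min(d,n-d)$, with $|\lambda_j|\ne1$ for all $j$, and with $|\lambda_2|\le2$.

**Construction of $\tilde\rho$.** Fix $d\ge0$, and suppose first that $n\ge2d+2$. In (6) we have $2r\le d$. By Lemma 5.1 and (R2), $\rho(V_1^M)_{d+1}(x)$ lies in a finite sum of constituents of $\operatorname{Val}_{d+1}$ with at most $d$ rows. By [ABS], each of these also occurs in $\operatorname{Val}_d$.

By hard Lefschetz, multiplication by $V_1$ from $\operatorname{Val}_d$ to $\operatorname{Val}_{d+1}$ has a continuous equivariant left inverse. By multiplicity one, its image contains the constituents just described. So there is a unique smooth section $\sigma_d$ of $\operatorname{Val}_d(TM)$ with
$$V_1\cdot\sigma_d=\rho(V_1^M)_{d+1}. \tag{7}$$
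By uniqueness, $\sigma_d$ is compatible with totally geodesic isometric immersions between manifolds of dimension at least $2d+2$.

For arbitrary $M$, define $\sigma_d$ by restriction from $M\times\mathbb R^{2d+2}$. Then (7) still holds, by restriction. Compatibility with a totally geodesic $\iota$ follows by applying the previous paragraph to $\iota\times\mathrm{id}$.

Put $\sigma=\sum_d\sigma_d$. Then $\sigma_0=\chi$ and $\rho(V_1^M)=\sigma\cdot V_1$. On sections of $\operatorname{Val}(TM)$ and $\operatorname{Curv}(TM)$, let $L$ multiply the degree $k$ component by $\sigma^k$. The map $L$ is multiplicative and commutes with globalization and with totally geodesic pull-backs. It induces the identity on the associated graded spaces, so it is bijective.

Hence $\tilde\rho=L^{-1}\rho$ has properties 1–3, and $\tilde\rho(V_1^M)=V_1$. By (F4), $\tilde\rho(V_k^M)=V_k$ for all $k$. This completes the proof of Theorem A. ∎

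## 6. Angular valuations

We use the definition in [W]. An element $\Psi\in\operatorname{Curv}(\mathbb R^n)$ is *angular* if there are functions $f_k$ on the unoriented Grassmannians such that, for all polytopes $A$,
$$\Psi(A,U)=\sum_k\sum_{\dim F=k}f_k(\bar F)\,\gamma(F,A)\operatorname{vol}_k(F\cap U).$$
Here $F$ runs over the faces of $A$, $\bar F$ is the direction space of $F$, and $\gamma$ is the external angle. A curvature measure $\Phi\in\mathcal C(M)$ is angular if every value of $\tau\Phi$ is angular.

The angular elements form a graded space $\bigoplus\operatorname{Ang}_k$. They are even, and they restrict to angular elements on subspaces. The space $\operatorname{Ang}_{n-1}$ consists of all even elements of $\operatorname{Curv}_{n-1}$, and $\operatorname{Ang}_n=\operatorname{Curv}_n$.

Recall that an even $\varphi\in\operatorname{Val}_k$ is determined by its Klain function, defined by $\varphi|_F=\operatorname{Kl}_\varphi(F)\operatorname{vol}_k$ on $k$-dimensional subspaces $F$ [K]. We use both main results of [W].

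- **(W1)** Every element of $\mathcal{LK}(M)$ is an angular valuation.
- **(W2)** For $k\le n-2$, the map $\Psi\mapsto\operatorname{Kl}_{\operatorname{glob}\Psi}=f_k$ identifies $\operatorname{Ang}_k$ with the restrictions of quadratic forms on $\bigwedge^k\mathbb R^n$ to the Grassmannian. Consequently,
$$\operatorname{Ang}_k\cong\bigoplus_{i=0}^{\min(k,n-k)}[2^i].$$

For $n/2\le k\le n$, let $R_k$ be the $[2^{n-k}]$-isotypic component of $\operatorname{Curv}_k$. Put $R_k=0$ for other $k$, and $R=\bigoplus R_k$.

**Lemma 6.1.** *Let $n/2\le k\le n$.*

1. *$R_k$ is irreducible and is contained in $\operatorname{Ang}_k$. In particular, $Q_k=\operatorname{glob}R_k$ if $k\le n-2$.*
2. *Let $U$ be a finite-dimensional module whose constituents have at most $2e$ boxes. Every equivariant map $R_k\otimes U\to\operatorname{Curv}_{k+e}$ has image in $R_{k+e}$.*

*Proof.* Put $j=n-k$. We claim that all constituents of $\operatorname{Curv}_k$ have at most $j$ rows, and that $[2^j]$ occurs at most once. This is clear for $j=0$.

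Let $j\ge1$ and $m=j-1$. By [BFS1, §2.2], $\operatorname{Curv}_k$ is the space of translation-invariant forms of bidegree $(k,m)$ on $\mathbb R^n\times S^{n-1}$, modulo the contact form $\alpha$ and $d\alpha$. At $v\in S^{n-1}$, the forms modulo $\alpha$ make up the $\mathrm O(n-1)$-module
$$\textstyle\bigwedge^kv^\perp\otimes\bigwedge^mv^\perp\otimes\det\;\cong\;\bigwedge^mv^\perp\otimes\bigwedge^mv^\perp .$$
Multiplication by $d\alpha$ is injective on forms of degree $n-3$ on the contact plane. So the multiples of $d\alpha$ form a copy of $\bigwedge^{m+1}v^\perp\otimes\bigwedge^{m-1}v^\perp$.

By Pieri's rule and (R4), the quotient is $\bigoplus_{i\le m}[2^i]$. Thus $\operatorname{Curv}_k$ is induced from this $\mathrm O(n-1)$-module. Frobenius reciprocity and (R3) prove the claim.

The module $[2^j]$ does occur in $\operatorname{Ang}_k$. For $j\ge2$ this is (W2), and for $j=1$ it occurs as the quadratic spherical harmonics. This proves 1.

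For 2 we may assume $e\le j$. By (R1), a constituent of the image arises from $(2^j)$ by at most $2e$ additions or removals of a box. By the claim, it has at most $j-e$ rows. Removing the last $e$ rows of $(2^j)$ already takes all $2e$ moves. So the constituent is $[2^{j-e}]$. ∎

**Lemma 6.2.** *If $k\le n-2$, $\varphi\in\operatorname{Val}_k(\mathbb R^n)$ and $\varphi\cdot\Delta$ is angular, then $\varphi\in\mathbb RV_k+\operatorname{glob}R_k$.*

*Proof.* We may assume $k\ge1$. Note that $\varphi=\operatorname{glob}(\varphi\cdot\Delta)$ lies in $\operatorname{glob}\operatorname{Ang}_k$.

Call a function $q$ on the Grassmannian of 2-planes *quadratic* if it is the restriction of a quadratic form on $\bigwedge^2\mathbb R^n$. For a unit vector $a$, put $\operatorname{Ric}_q(a)=\sum_bq(a\wedge b)$, summed over an orthonormal basis of $a^\perp$. This is a quadratic form in $a$. Let $\operatorname{scal}_q$ be its trace.

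*Step 1. If $n=k+2$, the quadratic function $\kappa(N)=\operatorname{Kl}_\varphi(N^\perp)$ has $\operatorname{Ric}_\kappa$ constant on the unit sphere.*

For quadratic $q$, consider the even valuation
$$\varphi_q=\int_{\operatorname{Gr}_2}q(W)\int_{W^\perp}\chi\big(\,\cdot\cap(W+z)\big)\,dz\,dW\in\operatorname{Val}_k ,$$
where $dW$ is the invariant probability measure. Take a $k$-face of a polytope $A$, with normal plane $N$. Let $C\subset N$ be its arc of outer unit normals.

A generic plane $W+z$ that meets the face cuts $A$ in a polygon with a vertex on the face. The normal cone at this vertex is spanned by the projection $\operatorname{pr}_WC$. Let $a,b$ be an orthonormal basis of $N$. As $a$ rotates in $N$ with unit speed, the direction of $\operatorname{pr}_Wa$ turns with speed $|\cos(W,N)|/|\operatorname{pr}_Wa|^2$. The projection of the face to $W^\perp$ has Jacobian $|\cos(W,N)|$.

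By (F6), the density of $(\varphi_q\cdot\Delta)(A,\cdot)$ on the face is therefore
$$\frac1{2\pi}\int_CD(a,b)\,da,\qquad D(a,b)=\int q(W)\,\frac{\cos^2(W,N)}{|\operatorname{pr}_Wa|^2}\,dW .$$

Write $W=\operatorname{span}(w,w')$, where $w=a\cos\theta+v\sin\theta$ and $v,w'$ are orthonormal vectors in $a^\perp$. The fraction in the integrand equals $\langle w',b\rangle^2$. Given $\theta$, the pair $(v,w')$ is uniformly distributed, and $\cos^2\theta$ has mean $2/n$. The mean of $q(W)$ for fixed $w'$ is thus
$$\frac2n\,q(a\wedge w')+\frac{n-2}n\cdot\frac{\operatorname{Ric}_q(w')-q(a\wedge w')}{n-2}=\frac{q(a\wedge w')+\operatorname{Ric}_q(w')}n .$$

The last numerator is a quadratic form $B$ on $a^\perp$ with trace $\operatorname{scal}_q$. The mean of $B(w')\langle w',b\rangle^2$ over the unit sphere of $a^\perp$ is $(\operatorname{tr}B+2B(b))/(n^2-1)$. Hence
$$D(a,b)=\frac{\operatorname{scal}_q+2q(N)+2\operatorname{Ric}_q(b)}{n(n^2-1)}. \tag{8}$$

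Taking $C$ to be the full circle gives $\kappa_q(N):=\operatorname{Kl}_{\varphi_q}(N^\perp)$:
$$\kappa_q(N)=\frac{\operatorname{scal}_q+2q(N)+\operatorname{Ric}_q(a)+\operatorname{Ric}_q(b)}{n(n^2-1)},\qquad \operatorname{Ric}_{\kappa_q}=\frac{\operatorname{scal}_q+\operatorname{Ric}_q}{n^2-1}.$$
If $\kappa_q=0$, these formulas give $\operatorname{scal}_q=0$, then $\operatorname{Ric}_q=0$, and then $q=0$. So $q\mapsto\kappa_q$ is a bijection of the finite-dimensional space of quadratic functions. Therefore $\varphi=\varphi_q$ for some $q$.

Angularity of $\varphi\cdot\Delta$ forces $D(a,b)$ to depend only on $N$. By (8), $\operatorname{Ric}_q$ is constant on every great circle, hence constant. So $\operatorname{Ric}_\kappa$ is constant.

*Step 2. General $n$.*

The $\varphi$ for which $\varphi\cdot\Delta$ is angular form a submodule of the multiplicity-free module $\operatorname{glob}\operatorname{Ang}_k$. We must show that it does not contain $[2^i]$ for $1\le i\le\min(k,n-k-1)$.

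Extend the inner product complex bilinearly. Put $z_p=e_{2p-1}+\sqrt{-1}\,e_{2p}$ and $Z=z_1\wedge\dots\wedge z_i$. The complexification of $[2^i]$ contains the highest weight vector with Klain function
$$L\mapsto\langle\operatorname{pr}_LZ,\operatorname{pr}_LZ\rangle .$$
These vectors are due to Strichartz; see [W, §4].

Choose a subspace $F$ of dimension $k+2$ that contains $e_1,e_2$ and the $e_{2p-1}$ for $2\le p\le i$, and is orthogonal to the $e_{2p}$ for $2\le p\le i$. The bounds on $i$ make this possible. Then
$$\zeta:=\operatorname{pr}_FZ=z_1\wedge e_3\wedge e_5\wedge\dots\wedge e_{2i-1}.$$
The restriction of our valuation to $F$ has $\kappa(a\wedge b)=\langle a\wedge b\wedge\zeta,a\wedge b\wedge\zeta\rangle$. Therefore
$$\operatorname{Ric}_\kappa(a)=(k+1-i)\langle a\wedge\zeta,a\wedge\zeta\rangle=-(k+1-i)\langle a,z_1\rangle^2 .$$
This is not constant. Since the hypothesis of the lemma passes to $F$, Step 1 excludes $[2^i]$. ∎

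For $\xi\in\mathbb R^n$ write $y_\xi=\sum\xi_iy_i$, and define $s_\xi$ and $Y_\xi$ in the same way.

**Lemma 6.3.** *If $k\le n-2$ and $\xi\ne0$, then $V_k\cdot Y_\xi\Delta\ne0$.*

*Proof.* Suppose otherwise. By rotation invariance, $V_k\cdot Y_i\Delta=0$ for all $i$. Multiply by $y_i$, globalize, and sum over $i$. This gives $V_k\cdot\psi=0$, where
$$\psi=\Delta_{|y|^2}-\sum_is_i^2=\Pi(\Delta_{|y|^2}).$$
The valuation $\psi$ is 2-homogeneous and invariant under rigid motions, so $\psi=cV_2$ by Hadwiger's theorem. Since $V_k\cdot V_2\ne0$, it suffices to show $c\ne0$. By Lemma 3.2(4) we may take $n=2$. We evaluate $\psi$ on the unit disc $\mathbb D$.

The Steiner point of a planar convex body is $\frac1\pi\int_{S^1}h(v)v\,dv$, where $h$ is its support function. Hence, on a neighbourhood of $\mathbb D$,
$$s_1=\frac1\pi\int_{S^1}v_1\int_{\mathbb R}\beta(r)\,\chi\big(\,\cdot\cap\{\langle y,v\rangle\ge r\}\big)\,dr\,dv ,$$
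where $\beta$ is a smooth cutoff equal to $1$ on $[-2,2]$.

The cap $\mathbb D\cap\{\langle y,v\rangle\ge\cos\theta\}$ has an arc of angle $2\theta$ and two corners of exterior angle $\pi-\theta$. Its Steiner point is therefore $\frac1\pi(\sin\theta+(\pi-\theta)\cos\theta)\,v$. By (F6),
$$s_1^2(\mathbb D)=\frac1\pi\int_0^\pi\big(\sin\theta+(\pi-\theta)\cos\theta\big)\sin\theta\,d\theta=\frac34 .$$
So $\psi(\mathbb D)=1-\frac32\ne0$. ∎

### Proof of Theorem C

*The listed valuations are angular.* For $\mathcal{LK}(M)$ this is (W1). Let $\rho(\nu)\in\Gamma(Q_k)$, and let $\Phi$ be angular. If $k\ge n-1$, then $\nu\cdot\Phi$ lies in $\mathcal C_{n-1}$ and its symbol of degree $n-1$ is even. So it is angular.

Now let $n/2\le k\le n-2$, which implies $k\ge2$. We may assume that $\tau\Phi$ has pure degree $l$. We may also assume $l\le n-2$, since otherwise $\nu\cdot\Phi=0$.

In (6), the factors other than $W$ have total tensor rank
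$$m_0+\sum_{i\ge1}(m_i+2)\le2d. \tag{9}$$
Apply Lemma 5.1 with $W=\operatorname{Ang}_l$, whose constituents have at most $2l$ boxes. It shows that $\rho(\Phi)_e(x)$ lies in a finite-dimensional module whose constituents have at most $2e$ boxes. By Lemma 6.1(2),
$$\rho(\nu\cdot\Phi)=\rho(\nu)\cdot\rho(\Phi)\in\Gamma(R).$$

Next apply Lemma 5.1 with $W=R_j$, for each $j$. By (9) and Lemma 6.1(2), the map $\rho\tau^{-1}$ sends $\Gamma(R)$ into itself. It is the identity plus terms that raise the degree, so it maps $\Gamma(R)$ onto itself. Hence $\tau(\nu\cdot\Phi)\in\Gamma(R)$, and $\nu\cdot\Phi$ is angular by Lemma 6.1(1).

*There are no others.* Let $\Omega=\tau^{-1}(\Delta)$, which is an angular curvature measure. Let $\mu\in\mathcal V_k(M)$ be angular. We show that $\mu$ agrees with a listed valuation modulo $\mathcal V_{k+1}$. The difference is again angular, so induction on $k$ finishes the proof.

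The symbol $\Lambda_k\mu\cdot\Delta$ of $\mu\cdot\Omega$ is angular. If $k\ge n-1$, globalizing it gives $\Lambda_k\mu\in\Gamma(Q_k)$, and we subtract $\rho^{-1}(\Lambda_k\mu)$.

Let $k\le n-2$. By Lemma 6.2, $\Lambda_k\mu=fV_k+\varphi$, where $f\in C^\infty(M)$ and $\varphi$ is a smooth section of $\operatorname{glob}R_k$. After subtracting $\rho^{-1}(\varphi)$ we may assume $\varphi=0$. It remains to show that $f$ is constant, because we can then subtract $fV_k^M$.

Fix $x$, and let $\xi=\operatorname{grad}f(x)$. Let $\Psi\in\operatorname{Ang}_{k+1}$ be the degree $k+1$ part of $\tau(\mu\cdot\Omega)$ at $x$. The degree $k$ part of $\tau(\mu\cdot\Omega)$ is $fV_k\cdot\Delta$. By Lemma 5.1, $\Omega^{(0)}=\Delta$ and $\Omega^{(1)}=0$.

Compute $(\mu\cdot\Omega)^{(k+1)}$ once by Lemma 3.1, and once by Lemma 5.1 and (F3). This gives
$$\mu^{(k+1)}\cdot\Delta=y_\xi\,V_k\cdot\Delta+\Psi .$$
Globalizing gives $\mu^{(k+1)}=s_\xi\cdot V_k+\operatorname{glob}\Psi$. Substituting this back yields
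$$V_k\cdot Y_\xi\Delta=(\operatorname{glob}\Psi)\cdot\Delta-\Psi .$$
Under $y\mapsto-y$ the left side is odd and the right side is even, so both vanish. By Lemma 6.3, $\xi=0$. Since $M$ is connected, $f$ is constant. ∎
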